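\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\def\geq{\geqslant}
\def\leq{\leqslant}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\cM{{\mathcal M}}
\def\cQ{{\mathcal Q}}
\def\SL{\operatorname{SL}}

\begin{document}

\title{The sextic invariants of a binary form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We investigate which invariants are needed to determine a general binary form of degree $d$. For all sufficiently large $d$ we prove that: the invariants of degree $6$ map the moduli space of $d$ unordered points on the line birationally onto its image; the field of invariants of binary forms of degree $d$ is generated by polynomial invariants of degree at most $6$. The number $6$ is optimal for odd $d$. For even $d$ the optimal number is $5$ or $6$.
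\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $V_d$ be the vector space of binary forms of degree $d$ in $x,y$, with its natural action of $G=\SL(2,\CC)$. For $d\geq 3$ the quotient $\cM_d=\PP(V_d)/\!\!/G$ has dimension $d-3$, and it is the moduli space of $d$ unordered points on the line. The polynomial invariants of degree $k$ on $V_d$, if there are any, define a rational map
\[
\varphi_{d,k}:\cM_d\dashrightarrow \PP^{N(d,k)-1},
\]
where $N(d,k)$ is the dimension of the space of these invariants.

The \emph{field of invariants} $\CC(V_d)^G$ is the quotient field of the ring $\CC[V_d]^G$ and has transcendence degree $d-2$. We denote by $\beta(d)$ the least $k$ such that this field is generated by polynomial invariants of degree at most $k$. Thus $\beta(d)$ is the degree one has to reach in order to separate general orbits. For example, the classical descriptions of the invariants of quintics and sextics (see \cite{GY}) give $\beta(5)=18$ and $\beta(6)=15$.

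The invariants of low degree are counted by the following result (see \cite[Ex.~11.34]{FH}).

\begin{thm}[Hermite's Reciprocity Law]\label{thm:hermite}
One has $N(d,k)=N(k,d)$.
\end{thm}

Generators of the ring $\CC[V_d]^G$ have been computed only for small $d$ (see, e.g., \cite{BP}). A theorem of Jordan bounds their degrees by $d^6$ (see \cite[\S 4.7]{DK}), and degree at least $d-1$ is always needed (see Remark \ref{rem:all}). The field of invariants is known to be rational (see \cite{Ka,BK}), and Maeda \cite{Ma} found explicit generators for $d=8$. The general classical method for finding generators of the field is the \emph{typical representation} of Hermite and Clebsch \cite{Cl}, in which a form is written in terms of its own covariants of order one or two. The invariants obtained in this way have degrees that grow at least linearly with $d$, and all the published bounds for $\beta(d)$ that we know of grow with $d$.

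Degree bounds for fields of invariants have recently been studied for finite groups (see \cite{BGHR,RS}) and in statistics, where they govern the number of noisy samples needed to recover an orbit (see \cite{BBK}). For the rotation group, invariants of degree $3$ determine a general band--limited function on the sphere up to finitely many orbits, once the band is large enough \cite{FLS}. They determine the orbit uniquely when the irreducible summands occur with suitable multiplicities \cite{Kak,BEKK}. These results use many summands at once. The space $V_d$ is irreducible and has at most one cubic invariant.

This leads to three questions:\\
\begin{inparaenum}
\item[(i)] for which $k$ is $\varphi_{d,k}$ birational onto its image?\\
\item[(ii)] how does $\beta(d)$ behave as $d$ grows, and what is its upper limit?\\
\item[(iii)] which explicit invariants suffice to determine a general form?
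\end{inparaenum}

Our main result is Theorem \ref{thm:main}: \emph{for all sufficiently large $d$ the map $\varphi_{d,6}$ is birational onto its image}. It is enough to use the invariants obtained by contracting three of the transvectants of the form with itself. We deduce in Theorem \ref{thm:field} that
\[
\beta(d)=6\ \text{ for large odd } d,\qquad 5\leq\beta(d)\leq 6\ \text{ for large even } d.
\]
In particular the upper limit in (ii) is $6$.

In \S\ref{sec:trans} we collect the facts on transvectants that we need. In \S\ref{sec:quad} we show that small sets of quadratic covariants are algebraically independent (Proposition \ref{prop:indep}). It follows that, from a certain order on, these covariants can be computed one after another from the sextic invariants. This recursion is a version of the \emph{frequency marching} used in \cite{BBK,BEKK}. In \S\ref{sec:inj} we prove that the quadratic covariants of order at most $24\sqrt d$ determine a general form up to sign (Proposition \ref{prop:inj}). In \S\ref{sec:main} we find the starting values for the recursion, by an argument on transcendence degrees (Proposition \ref{prop:start}), and we prove the two theorems.

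We expect that $\beta(d)=5$ for large even $d$. Our method does not decide this.

The ground field is $\CC$. A form is called \emph{generic} if its coefficients are algebraically independent over $\QQ$. A generic form belongs to every dense constructible subset of $V_d$ defined over $\QQ$. Logarithms are natural.

\section{Some remarks on transvectants}\label{sec:trans}

For $u\in V_p$, $v\in V_q$ and $0\leq k\leq\min(p,q)$, the $k$--th \emph{transvectant} is
\[
(u,v)_k=\sum_{i=0}^k(-1)^i\binom ki\,
\frac{\partial^k u}{\partial x^{k-i}\partial y^i}\,
\frac{\partial^k v}{\partial x^{i}\partial y^{k-i}}\ \in V_{p+q-2k}.
\]
These are the projections in the Clebsch--Gordan decomposition of $V_p\otimes V_q$.

We set $V=V_d$, $j=d/2$ and $W=\{-j,-j+1,\ldots,j\}$. The monomial of \emph{weight} $w\in W$ is $e_w=x^{j+w}y^{j-w}$. For an integer $a\geq0$ we set $H_a=V_{2a}$, with basis $e_{a,m}=x^{a+m}y^{a-m}$, $|m|\leq a$. Weights add under transvection. For $u,v\in V$ and $0\leq a\leq d$ we write
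\[
[u,v]_a=(u,v)_{d-a}\in H_a,\qquad\text{so that}\quad [v,u]_a=(-1)^{d-a}[u,v]_a .
\]
A \emph{level} is an integer $a$ with $2\leq a\leq d$ and $a\equiv d\pmod 2$. The \emph{quadratic covariant of level $a$} is
\[
q_a(f)=[f,f]_a\in H_a .
\]

Three positive integers $a,b,c$ form a \emph{triangle} if none of them exceeds the sum of the other two. In this case, for $u\in H_a$, $v\in H_b$, $z\in H_c$, we set
\[
u*_cv=(u,v)_{a+b-c}\in H_c,\qquad T(u,v,z)=(u*_cv,z)_{2c}\in\CC .
\]
We use this notation only for triangles. The trilinear form $T$ is invariant and nonzero. By irreducibility, it remains nonzero when any one argument is fixed to be a nonzero vector. For each triangle of levels we get an invariant of degree $6$ (possibly zero)
\begin{equation}\label{eq:J}
J_{abc}(f)=T\big(q_a(f),q_b(f),q_c(f)\big).
\end{equation}

\begin{lemma}\label{lem:extreme}
Let $a,b,c$ be a triangle. If $|m|\leq b$ and $|m\pm a|\leq c$, then $e_{a,\pm a}*_ce_{b,m}$ is a nonzero multiple of $e_{c,m\pm a}$.
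\end{lemma}

\begin{proof}
By symmetry we may take the plus sign. Set $k=a+b-c$. Then $(x^{2a},v)_k$ is a nonzero constant times $x^{2a-k}\,\partial^kv/\partial y^k$. For $v=e_{b,m}$ this is nonzero, because $b-m\geq k$.
\end{proof}

For $|m|\leq a\leq d$ and $w,m-w\in W$, define $\alpha_{a,m}(w)$ by
\[
[e_w,e_{m-w}]_a=\alpha_{a,m}(w)\,e_{a,m}.
\]
These coefficients are classically expressed by Hahn polynomials. We need only the following part of that description.

\begin{lemma}\label{lem:hahn}
The function $\alpha_{|m|,m}$ vanishes nowhere, and
\[
\alpha_{a,m}(w)=\alpha_{|m|,m}(w)\,P_{a,m}(w),
\]
where $P_{a,m}$ is a polynomial of degree exactly $a-|m|$ satisfying
\[
P_{a,m}(m-w)=(-1)^{a-|m|}P_{a,m}(w).
\]
\end{lemma}

\begin{proof}
By symmetry we may assume $m\geq0$. Identify an endomorphism $A$ of $V$ with the bilinear form $(Au,v)_d$. Then $\operatorname{End}(V)=E_0\oplus\cdots\oplus E_d$, where $E_a\simeq H_a$ is spanned by the coefficients of $[u,v]_a$. The elements of $E_0\oplus\cdots\oplus E_a$ that lower weights by $m$ form a space of dimension $a-m+1$. Viewed as functions of $w$, by evaluation on $(e_w,e_{m-w})$, they have the basis $\alpha_{m,m},\ldots,\alpha_{a,m}$.

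Consider the operators $X=x\partial_y$, $Y=y\partial_x$ and $Z=\frac12(x\partial_x-y\partial_y)$. The products of at most $a$ of them span a submodule of $\operatorname{End}(V)$ with no weight above $a$, so they lie in $E_0\oplus\cdots\oplus E_a$. This applies to $Y^mP(Z)$, for any polynomial $P$ of degree at most $a-m$. The corresponding function is $\omega(w)P(w)$, where $\omega(w)=(Y^me_w,e_{m-w})_d$ vanishes nowhere. Since $w$ takes $d+1-m$ values, these functions form a space of dimension $a-m+1$, which must be the span of $\alpha_{m,m},\ldots,\alpha_{a,m}$. As this holds for every $a$, we get all the assertions except the last. The last follows from $\alpha_{a,m}(m-w)=(-1)^{d-a}\alpha_{a,m}(w)$.
\end{proof}

Next we determine the symmetries of $T$ when $*$ is the product or the Jacobian of two forms.

\begin{lemma}\label{lem:rigid}
Let $2\leq b<c$, let $\varepsilon\in\{0,1\}$, and set $p=b+c-\varepsilon$. Let $R_b,R_c,R_p$ be endomorphisms of $H_b,H_c,H_p$ such that
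\begin{equation}\label{eq:rigid}
T(R_bu,R_cv,R_pz)=T(u,v,z)\qquad\text{for all } u,v,z .
\end{equation}
Then there is a $g\in G$ such that each of $R_b,R_c,R_p$ is a nonzero scalar multiple of the action of $g$.
\end{lemma}

\begin{proof}
A vector in the kernel of one of the three maps annihilates $T$, so the maps are invertible. For $z\in H_p$ let $B_z$ be the bilinear form $T(\cdot,\cdot,z)$. We claim that $B_z$ has rank at most $1+\varepsilon$ if and only if $z$ is a power of a linear form.

For $u=x^{2b-i}y^i$ and $v=x^{2c-l}y^l$, the form $(u,v)_\varepsilon$ is a monomial whose coefficient is $1$ if $\varepsilon=0$ and $2(bl-ci)$ if $\varepsilon=1$. For $z=x^ky^{2p-k}$, the matrix of $B_z$ is supported on the antidiagonal $i+l=k+\varepsilon$. Up to a common factor, its entries there are these coefficients. If $k=0$ or $k=2p$, the rank is $1+\varepsilon$. Otherwise the antidiagonal has at least $2+\varepsilon$ entries. If $\varepsilon=0$, none of them vanishes. If $\varepsilon=1$, at most one vanishes, and none does when there are only three, because $b\neq c$. So the rank is at least $2+\varepsilon$. Finally, if $z$ is not a power of a linear form, it has a root of multiplicity $k$ with $0<k<2p$. The closure of its orbit in $\PP(H_p)$ then contains $x^ky^{2p-k}$, and the claim follows by semicontinuity.

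By the claim and \eqref{eq:rigid}, $R_p$ preserves the rational normal curve in $\PP(H_p)$, so it is a multiple of some $g\in G$. Composing the three maps with $g^{-1}$, we may assume that $R_p$ is scalar. Then, for every nonzero linear form $\ell$, the map $R_b$ preserves the left kernel of $B_{\ell^{2p}}$, which consists of the forms divisible by $\ell^{1+\varepsilon}$. Intersecting these kernels, we see that $(\ell_1\cdots\ell_n)^{1+\varepsilon}$ is an eigenvector of $R_b$ whenever $n=2b/(1+\varepsilon)$ and the $\ell_i$ are pairwise non--proportional. These eigenvectors form an irreducible set, so they lie in a single eigenspace. Since they span $H_b$, the map $R_b$ is scalar. The same argument applies to $R_c$.
\end{proof}

\section{Quadratic covariants of small order}\label{sec:quad}

The coefficients of all the quadratic covariants together satisfy many relations. We first show that a small set of levels gives none.

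\begin{proposition}\label{prop:indep}
Let $A$ be a set of $s\geq1$ levels, all at most $c$. If $d\geq 50\,sc\log c$, then the map
\[
q_A=(q_a)_{a\in A}:V\longrightarrow H_A:=\bigoplus_{a\in A}H_a
\]
is dominant.
\end{proposition}

\begin{proof}
For $|m|\leq c$, let $H_A(m)$ be the subspace of weight $m$. For $h\in W$ with $|h|\leq j-c$, set
\[
z_m(h)=\big([e_h,e_{m-h}]_a\big)_{a\in A}\in H_A(m).
\]
The polynomials $P_{a,m}$, for fixed $m$, have distinct degrees, all at most $c$. So by Lemma \ref{lem:hahn} a proper subspace of $H_A(m)$ contains $z_m(h)$ for at most $c$ values of $h$.

We choose weights $h_1,h_2,\ldots$ with $|h_i|\leq j-c$ and with mutual distances greater than $2c$, as follows. Suppose that $h_1,\ldots,h_k$ have been chosen. Let $U_m$ be the span of $z_m(h_1),\ldots,z_m(h_k)$, and let $\delta_k$ be the sum over $m$ of the codimensions of $U_m$ in $H_A(m)$. If $\delta_k=0$ we stop. Otherwise at least $\delta_k/s$ of the subspaces $U_m$ are proper. There are at least
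\begin{equation}\label{eq:cand}
d+1-2c-k(4c+1)
\end{equation}
candidates for $h_{k+1}$. If this number is at least $2c$, each proper $U_m$ is enlarged by at least half of the candidates. Hence some candidate enlarges at least half of the proper $U_m$. With this choice,
\[
\delta_{k+1}\leq\Big(1-\frac1{2s}\Big)\delta_k .
\]
Since $\delta_0\leq s(2c+1)\leq c^4$, we can have $\delta_k\geq1$ only for $k\leq 8s\log c$. For these $k$ the number \eqref{eq:cand} is at least $2c$, by the hypothesis on $d$. So the construction continues until $\delta_k=0$.

Set $f=\sum_{i=1}^k e_{h_i}$. For $|m|\leq c$ and $l\neq i$ we have $|h_l+m-h_i|>c$. Therefore the differential of $q_A$ at $f$ sends $e_{m-h_i}$ to $2z_m(h_i)$. These vectors span $H_A$, so the differential is surjective.
\end{proof}

On the other hand, the products of few forms suffice to span $H_c$.

\begin{lemma}\label{lem:span}
There is an integer $c_0\geq6$, independent of $d$, with the following property. Let $c\geq c_0$ be a level and let $E$ be a set of at most two levels. Then there are a set $A$ of at most $5\sqrt c$ levels, all less than $c$ and not in $E$, and forms $u_a\in H_a$, for $a\in A$, such that the products $u_a*_cu_b$, with $a,b\in A$, span $H_c$.
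\end{lemma}

\begin{proof}
Set $r=\lceil\sqrt c\,\rceil$. If $c$ is large, the interval $[c/2,3c/4]$ contains two disjoint strings $A^+$ and $A^-$ of $r$ consecutive levels, both disjoint from $E$. Put $u_a=e_{a,\pm a}$ for $a\in A^\pm$.

Write $A^+=\{t,t+2,\ldots,t+2r-2\}$ and consider the integers
\[
m=-t+2rk+\eta,\qquad 0\leq k\leq \frac c{2r},\quad \eta\in\{0,1\}.
\]
There are at most $\sqrt c+2$ of them, they satisfy $|m|\leq 3c/4$, and the translates $m+A^+$ cover $\{0,1,\ldots,c\}$. In the same way, at most $\sqrt c+2$ translates $m-A^-$, with $|m|\leq3c/4$, cover $\{-c,\ldots,0\}$. If $c$ is large, we can assign to all these integers $m$ distinct levels $b\notin E$ with $3c/4<b<c$. Put $u_b=e_{b,m}$.

We have used at most $2r+2\sqrt c+4\leq5\sqrt c$ levels. If $a\in A^\pm$ and $b$ is one of the assigned levels, then $a,b,c$ is a triangle. By Lemma \ref{lem:extreme}, the products $u_a*_cu_b$ include a nonzero multiple of every monomial in $H_c$.
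\end{proof}

From now on we fix $c_0$ and set
\[
M=\lfloor12\sqrt d\rfloor .
\]

\begin{corollary}\label{cor:span}
Let $d$ be sufficiently large and let $f\in V$ be generic. Let $c$ be a level with $c_0\leq c\leq M$, and let $E$ be a set of at most two levels. Then $H_c$ is spanned by the forms $q_a(f)*_cq_b(f)$, where $a,b$ are levels less than $c$ and not in $E$.
\end{corollary}

\begin{proof}
Take $A$ as in Lemma \ref{lem:span}. The spanning condition defines a nonempty open subset of $H_A$, which is defined over $\QQ$. For large $d$ we have $d\geq250M^{3/2}\log M$, so $q_A$ is dominant by Proposition \ref{prop:indep}.
\end{proof}

\section{Recovering a form from its quadratic covariants}\label{sec:inj}

In this section we show that the levels up to $M$ determine the form. We look at the common singular points of the quadrics that are singular at a given point. This is the method of stress matrices in rigidity theory \cite{Co,GHT} and of contact loci in the theory of secant varieties \cite{CC}.

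\begin{proposition}\label{prop:inj}
Let $d$ be sufficiently large and let $f\in V$ be generic. If $f'\in V$ satisfies $q_a(f')=q_a(f)$ for all levels $a\leq M$, then $f'=\pm f$.
\end{proposition}

Let $\cQ$ be the space of symmetric bilinear forms on $V$ spanned by the coefficients of $[u,v]_a$, for all levels $a\leq M$. We regard its elements as symmetric matrices indexed by $W$, and we write $v=\sum v_we_w$ for $v\in V$. For $f\in V$ set
\[
\cQ_f=\{Q\in\cQ: Qf=0\}.
\]
Proposition \ref{prop:inj} will be deduced from a computation at one particular form.

\begin{lemma}\label{lem:special}
Let $d$ be sufficiently large. Set $r=\lceil\sqrt d\,\rceil$ and
\[
S=\{-j,\,-j+r,\,-j+2r,\ldots\}\cap W,\qquad f_0=\sum_{h\in S}e_h .
\]
Then:\\
\begin{inparaenum}
\item[(i)] if $Q(f_0,v)=0$ for all $Q\in\cQ$, then $v=0$;\\
\item[(ii)] if $Qv=0$ for all $Q\in\cQ_{f_0}$, then $v$ is a multiple of $f_0$.
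\end{inparaenum}
\end{lemma}

\begin{proof}
Call an unordered pair $\{w,w'\}$ of weights, possibly equal, \emph{admissible} if $2\leq|w+w'|\leq7r$. We claim that for each admissible pair there is a $Q_{w,w'}\in\cQ$ such that:\\
\begin{inparaenum}
\item[$\bullet$] it is supported on the pairs with sum $m=w+w'$;\\
\item[$\bullet$] its entry at $\{w,w'\}$ is $1$;\\
\item[$\bullet$] its entries at all the other pairs meeting $S$ are $0$.
\end{inparaenum}

Indeed, let $a_0,a_0+2,\ldots,a_0+2n-2$ be the levels between $|m|$ and $M$. For large $d$ we have
\[
n\geq\frac{M-7r}2\geq\sqrt d+2\geq|S|+1 .
\]
The function $\alpha_{a_0,m}(t)$ vanishes nowhere. If $a_0=|m|$, this is part of Lemma \ref{lem:hahn}. If $a_0=|m|+1$, then $P_{a_0,m}(t)$ is proportional to $2t-m$, which is an odd integer for $t\in W$. By Lemma \ref{lem:hahn} again, the functions $\alpha_{a,m}$ for these $n$ levels span the space of all products of $\alpha_{a_0,m}(t)$ by a polynomial of degree less than $n$ in $(2t-m)^2$. Now $(2t-m)^2$ separates the unordered pairs $\{t,m-t\}$, so we can prescribe the entries at any $n$ of them. At most $|S|$ of these pairs meet $S$, and the claim follows.

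For $w\in W$, the set $I_w=\{w'\in W:|w+w'|\leq6r\}$ consists of at least $6r+1$ consecutive weights, of which between $6$ and $13$ lie in $S$. The pair $\{w,w'\}$ fails to be admissible for at most three $w'\in I_w$, and at most one of these is in $S$. Hence $w$ forms an admissible pair with some element of $S$, and also with some element of $W\setminus S$.

Moreover, let $h$ and $h'=h+r$ be consecutive elements of $S$. Then there are distinct $k,k'\in S\setminus\{h,h'\}$ forming admissible pairs with both $h$ and $h'$. Indeed, at most four elements of $I_h\cap S$ are excluded by these conditions.

Let $v$ be as in (i). For an admissible pair $\{h,w\}$ with $h\in S$ and $w\neq h$, we have
\[
Q_{h,w}(f_0,v)=\begin{cases}v_w&\text{if } w\notin S,\\ v_h+v_w&\text{if } w\in S.\end{cases}
\]
So $v$ is supported on $S$, and $v_h=-v_k=v_{h'}$ for $h,h',k$ as above. Thus $v$ is constant on $S$, and the constant equals its own opposite. This proves (i).

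Let $v$ be as in (ii). If $w\notin S$, choose an admissible pair $\{w,w'\}$ with $w'\notin S$. Then $Q_{w,w'}f_0=0$, and row $w'$ of the equation $Q_{w,w'}v=0$ gives $v_w=0$. So $v$ is supported on $S$. With $h,h',k,k'$ as above, the matrix
\[
Q=Q_{h,k}-Q_{h',k}-Q_{h,k'}+Q_{h',k'}
\]
belongs to $\cQ_{f_0}$. Row $k$ of the equation $Qv=0$ gives $v_h=v_{h'}$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inj}]
By Lemma \ref{lem:special}(i), the map $\cQ\to V^\vee$, $Q\mapsto Qf$, is surjective for $f=f_0$. Hence its kernels $\cQ_f$ form a vector bundle over a neighbourhood of $f_0$. By Lemma \ref{lem:special}(ii) and semicontinuity, for generic $f$ the common kernel of the elements of $\cQ_f$ is the line $\CC f$.

Define $q:V\to\cQ^\vee$ by $q(v)(Q)=Q(v,v)$, and let $Y$ be the closure of its image. For any $v$, the annihilator of the image of the differential $dq_v$ is $\cQ_v$. Since $f$ is generic, the image of $dq_f$ is the tangent space to $Y$ at $q(f)$. Since $q(f')=q(f)$, this tangent space contains the image of $dq_{f'}$. Therefore $\cQ_f\subseteq\cQ_{f'}$, which gives $f'\in\CC f$. As $q(f')=q(f)\neq0$, we get $f'=\pm f$.
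\end{proof}

\section{Birationality of the sextic map}\label{sec:main}

By Corollary \ref{cor:span}, the invariants \eqref{eq:J} determine each $q_c(f)$ with $c_0\leq c\leq M$, once the covariants of lower level are known. It remains to deal with the first levels.

\begin{proposition}\label{prop:start}
Let $d$ be sufficiently large. Let $f,f'\in V$ be two generic forms on which all the invariants $J_{abc}$ take the same values. Then there are $g\in G$ and $\mu\in\CC$, with $\mu^3=1$, such that
\[
q_a(f')=\mu\,g\cdot q_a(f)\qquad\text{for all levels } a<c_0 .
\]
\end{proposition}

\begin{proof}
Let $\varepsilon\in\{0,1\}$ be congruent to $d$ modulo $2$, and set $D=c_0^2$. Let $n_0$ be the least level which is at least $c_0$, and define
\[
n_{i+1}=2n_i+6-\varepsilon\quad(0\leq i\leq D),\qquad L=n_{D+1}.
\]
The number $L$ is bounded independently of $d$. We may therefore assume that $L\leq M$ and $d\geq50L^2\log L$. Set $\rho_a=q_a(f)$ and $\sigma_a=q_a(f')$. By Proposition \ref{prop:indep}, the coefficients of the $\rho_a$ with $a\leq L$ are algebraically independent over $\QQ$. In what follows the subscripts of $\rho$ and $\sigma$ are always levels, and adjoining a form to a field means adjoining its coefficients.

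Let $c$ be a level with $c_0\leq c\leq L$, and let $E$ be a set of at most two levels. By hypothesis,
\[
(\sigma_a*_c\sigma_b,\sigma_c)_{2c}=(\rho_a*_c\rho_b,\rho_c)_{2c}.
\]
By Corollary \ref{cor:span} applied to $f'$, we can choose $2c+1$ of these equations, with $a,b<c$ and $a,b\notin E$, for which the forms $\sigma_a*_c\sigma_b$ are a basis of $H_c$. Solving them, we get a matrix $R_c$ such that
\begin{equation}\label{eq:lin}
\sigma_c=R_c\rho_c,\qquad R_c\ \text{ has entries in }\ \QQ(\rho_a,\sigma_a: a<c,\ a\notin E).
\end{equation}

For a level $n$ with $n_0\leq n\leq L$, set
\[
F_n=\QQ(\rho_a:a\leq n),\qquad K_n=F_n(\sigma_a:a\leq n),
\]
and let $\tau(n)$ be the transcendence degree of $K_n$ over $F_n$. By \eqref{eq:lin} and induction, $K_n=F_n(\sigma_a:a<c_0)$. Hence $\tau$ is non--increasing and $0\leq\tau(n)\leq D$. So there is an $i\leq D$ with $\tau(n_i)=\tau(n_{i+1})$. For the rest of the proof we fix
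\[
n=n_i,\qquad b=n+2,\qquad c=n+4,\qquad p=n_{i+1}=b+c-\varepsilon .
\]
Since $\tau(p)=\tau(n)$, the extensions $K_p/K_n$ and $F_p/F_n$ have the same transcendence degree. Both are generated by the coefficients of the $\rho_a$ with $n<a\leq p$, so these coefficients are algebraically independent over $K_n$. In particular, the coefficients of $\rho_b,\rho_c,\rho_p$ are algebraically independent over
\[
K=K_n(\rho_a:c<a<p).
\]

Now apply \eqref{eq:lin}, with $E=\{b,c\}$, to the levels $b,c,c+2,\ldots,p$ in succession. We find that $\sigma_a$ has coefficients in $K$ for $c<a<p$, and that
\[
\sigma_b=R_b\rho_b,\qquad\sigma_c=R_c\rho_c,\qquad\sigma_p=R_p\rho_p,
\]
where the three matrices have entries in $K$. The equality $J_{bcp}(f')=J_{bcp}(f)$ is thus a polynomial relation over $K$ among the coefficients of $\rho_b,\rho_c,\rho_p$. It must be an identity, that is, \eqref{eq:rigid} holds. By Lemma \ref{lem:rigid} there are $g\in G$ and nonzero $\lambda_b,\lambda_c\in\CC$ with $R_b=\lambda_bg$ and $R_c=\lambda_cg$.

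Let $a\leq n$ be any level. Since $c-b=2\leq a$, the levels $a,b,c$ form a triangle. The equality $J_{abc}(f')=J_{abc}(f)$ is also a relation over $K$, so
\[
T(\sigma_a,R_bu,R_cv)=T(\rho_a,u,v)\qquad\text{for all } u\in H_b,\ v\in H_c .
\]
By the invariance of $T$, the vector $\lambda_b\lambda_c\,g^{-1}\sigma_a-\rho_a$ annihilates $T$, and so it is zero. Hence $\sigma_a=\mu g\rho_a$ for all $a\leq n$, with $\mu=(\lambda_b\lambda_c)^{-1}$.

Finally, $n-4,n-2,n$ is a triangle of levels, and $T(\rho_{n-4},\rho_{n-2},\rho_n)\neq0$ by algebraic independence. Comparing with $T(\sigma_{n-4},\sigma_{n-2},\sigma_n)$, we get $\mu^3=1$.
\end{proof}

We can now prove our main result.

\begin{thm}\label{thm:main}
There is an integer $d_0$ such that, for every $d\geq d_0$, there is a dense Zariski open subset $U\subset V_d$ with the following property. If $f\in U$ and $f'\in V_d$ satisfy $J_{abc}(f')=J_{abc}(f)$ for all triangles of levels, then
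\begin{equation}\label{eq:orbit}
f'=\zeta\,g\cdot f\qquad\text{for some } g\in G \text{ and some } \zeta\in\CC \text{ with }\zeta^6=1 .
\end{equation}
In particular, $\varphi_{d,6}$ is birational onto its image for $d\geq d_0$.
\end{thm}

\begin{proof}
Assume first that $f$ and $f'$ are both generic. Take $g$ and $\mu$ as in Proposition \ref{prop:start}, choose $\zeta$ with $\zeta^2=\mu$, and set $f''=\zeta^{-1}g^{-1}f'$. Then $\zeta^6=1$, the invariants $J_{abc}$ agree on $f$ and $f''$, and $q_a(f'')=q_a(f)$ for $a<c_0$.

Let $c$ be a level with $c_0\leq c\leq M$, and suppose that $q_a(f'')=q_a(f)$ for all $a<c$. Then
\[
\big(q_a(f)*_cq_b(f),\ q_c(f'')-q_c(f)\big)_{2c}=0
\]
for all triangles of levels $a,b,c$ with $a,b<c$. By Corollary \ref{cor:span} we get $q_c(f'')=q_c(f)$. By induction this holds for all levels $c\leq M$, and Proposition \ref{prop:inj} gives $f''=\pm f$. So \eqref{eq:orbit} holds.

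Next let only $f$ be generic. Let $J$ be the polynomial map whose components are the $J_{abc}$, and let $t$ be the dimension of its image. An irreducible component $Z$ of the fibre $J^{-1}(J(f))$ has dimension at least $d+1-t$. It is defined over the algebraic closure of $\QQ(J(f))$, which has transcendence degree $t$ over $\QQ$. The points of $Z$ that are generic over this field are dense in $Z$, and by counting transcendence degrees they are generic forms. So they satisfy \eqref{eq:orbit}. Since $f$ has distinct roots, its orbit is closed, and therefore all the points of $Z$ satisfy \eqref{eq:orbit}.

The set of forms $f$ whose fibre is described by \eqref{eq:orbit} is constructible and contains all generic forms. Hence it contains a dense open subset $U$. If two forms have proportional, nonzero vectors of sextic invariants, we can rescale one of the forms so that the vectors are equal. Thus $\varphi_{d,6}$ is generically injective, and so it is birational onto its image.
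\end{proof}

Applying this to $d=2g+2$ we get:

\begin{corollary}\label{cor:hyper}
A general hyperelliptic curve of sufficiently large genus $g$ is determined, among all hyperelliptic curves of genus $g$, by the ratios of the sextic invariants of the binary form defining its branch locus.
\end{corollary}

We turn to the field of invariants and to the optimality of the degree.

\begin{thm}\label{thm:field}
Let $d\geq\max(d_0,16)$. Then:\\
\begin{inparaenum}
\item[(i)] the field $\CC(V_d)^G$ is generated by polynomial invariants of degree at most $6$;\\
\item[(ii)] $\beta(d)=6$ if $d$ is odd, and $5\leq\beta(d)\leq6$ if $d$ is even;\\
\item[(iii)] if $d$ is odd, $6$ is the least $k$ for which $\varphi_{d,k}$ is birational onto its image, and also the least for which it is generically finite.
\end{inparaenum}
\end{thm}

\begin{proof}
The ring of invariants of the quartic is freely generated in degrees $2$ and $3$. So Theorem \ref{thm:hermite} gives $1\leq N(d,4)\leq d/6+1$. The quintic has nonzero invariants of degrees $4$ and $18$, hence of every even degree at least $16$. So $N(d,5)\geq1$ if $d$ is even.

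Let $f$ be general, and suppose that all invariants of degree at most $6$ agree on $f$ and $f'$. Then \eqref{eq:orbit} holds, and a nonzero invariant of degree $4$ forces $\zeta=\pm1$. If $d$ is odd, $-f$ lies in the orbit of $f$. If $d$ is even, a nonzero invariant of degree $5$ forces $\zeta=1$. So the invariants of degree at most $6$ separate general orbits. In characteristic zero, any finite set of rational invariants that separates general orbits generates the field of invariants (see \cite[Lemma 2.1]{PV}). This proves (i).

By Theorem \ref{thm:hermite} we also have $N(d,1)=0$, $N(d,2)\leq1$ and $N(d,3)\leq1$. Hence the invariants of degree at most $4$ generate a field of transcendence degree at most $d/6+3<d-2$. If $d$ is odd, there is no nonzero invariant of odd degree, because $-1\in G$ acts on $V_d$ as $-1$. Together with (i) and Theorem \ref{thm:main}, this gives (ii) and (iii).
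\end{proof}

\begin{remark}\label{rem:all}
Invariants of bounded degree cannot separate all the forms with distinct roots. The form $x^d+xy^{d-1}$ has distinct roots. An invariant of degree $k>0$ that does not vanish on it must contain a monomial of weight zero in the coefficients of $x^d$ and $xy^{d-1}$. If $i$ is the exponent of the first of these, then $id=(k-i)(d-2)$, that is, $2i(d-1)=k(d-2)$. So $d-1$ divides $k$. Thus every invariant of positive degree less than $d-1$ vanishes on this form, while the discriminant does not.
\end{remark}

\begin{remark}\label{rem:open}
All the estimates above are effective. However, the value of $d_0$ that they give is very large, because of the sequence $n_i$ in the proof of Proposition \ref{prop:start}. The cases $d=5$ and $d=6$ show that some lower bound on $d$ is necessary, and we do not know the best one.

For even $d$, Theorem \ref{thm:hermite} shows that $N(d,5)$ grows quadratically with $d$. We conjecture that $\varphi_{d,5}$ is birational onto its image for large even $d$, which would give $\beta(d)=5$. The proof of Proposition \ref{prop:start} needs invariants that are linear in each of three covariants of bounded order. For large $d$ such invariants first occur in degree $6$, so a different argument would be needed in degree $5$.
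\end{remark}

\end{document}
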